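# The components of deformation spaces of Kleinian groups

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $M$ be a compact hyperbolizable 3-manifold with nonempty boundary and nonabelian fundamental group, and let $AH(M)$ be the space of marked hyperbolic 3-manifolds homotopy equivalent to $M$. For incompressible boundary, Anderson, Canary and McCullough determined how the marked homeomorphism type can change in an algebraic limit. Together with the Density Theorem, their result enumerates the components of $AH(M)$. We remove the hypothesis on the boundary. For every $M$, we determine which types occur as limits of a given type, enumerate the components of $AH(M)$, and decide when there are finitely many and which are open. For compressible boundary, components can accumulate on one another, and a component need not be connected by finite chains of bumping.

## 1. Introduction

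This paper concerns the global topology of the deformation space $AH(M)$. Its interior $MP(M)$ has one component for each marked homeomorphism type, and is dense by theorems of Namazi–Souto [21] and Ohshika [23]. To find the components of $AH(M)$, one must therefore understand how the homeomorphism type changes in algebraic limits.

Anderson and Canary [2] discovered that it can change, so that components of $MP(M)$ can *bump*, that is, have intersecting closures. When $\partial M$ is incompressible, Anderson, Canary and McCullough [3] proved that the possible changes are exactly the primitive shuffles. In that case the components of $AH(M)$ are open, and each is the closure of finitely many mutually bumping components of $MP(M)$. Holt [14] showed that these all bump at one point. Bromberg and Holt [8] produced self-bumping from any primitive essential annulus, with no assumption on the boundary. Bromberg [7] and Magid [19] found deformation spaces of surface groups which are not locally connected. See [6] and [11] for further developments. To our knowledge, neither the possible changes of type nor the components of $AH(M)$ had been determined for compressible boundary.

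We determine both. A manifold with compressible boundary is assembled from balls and pieces with incompressible boundary by attaching 1-handles. In a limit of manifolds of one type, the pieces may be shuffled, and the foot of a handle may cross an annulus whose core can become parabolic. These changes do not account for the components of $AH(M)$, because infinitely many different types can converge to a single point. The relation that does account for them is obtained by removing such annuli from a piece, then removing the new ones that appear, and so on. What remains is a barrier which no foot can cross within a connected family.

The proofs use the results of [3] for the pieces. Our examples combine the wrapping construction of [2] and [3] with the remarking by high powers of a short curve familiar from Kerckhoff and Thurston [18]. The main difficulty is that the resulting invariant is not locally constant. We show instead that it defines a closed equivalence relation with countably many classes.

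## 2. Statement of results

Throughout, $M$ is compact, oriented and hyperbolizable, $\partial M\neq\emptyset$, and $G=\pi_1(M)$ is nonabelian. Let $\mathcal D(G)$ be the space of discrete faithful representations into $\mathrm{PSL}_2(\mathbf C)$, so that $AH(M)$ is its quotient by conjugation. Let $\mathcal A(M)$ be the set of marked, oriented homeomorphism types (*types*, for short) of compact hyperbolizable manifolds homotopy equivalent to $M$. The type of the compact core defines a map $\Psi\colon AH(M)\to\mathcal A(M)$. Write $U_y$ for the component of $MP(M)$ of type $y$.

Suppose that $R$ has incompressible boundary and characteristic submanifold $\Sigma(R)$. A solid torus component $V$ of $\Sigma(R)$ is *primitive* if each annulus of $V\cap\partial R$ carries $\pi_1(V)$. A homotopy equivalence $s\colon R\to R'$ is a *primitive shuffle* if there are unions $\mathcal V$ and $\mathcal V'$ of primitive solid torus components such that $s^{-1}(\mathcal V')=\mathcal V$ and $s$ is an orientation-preserving homeomorphism between the closures of their complements. This defines an equivalence relation on $\mathcal A(R)$ with quotient $\widehat{\mathcal A}(R)$. The quotient is infinite exactly when $R$ has *double trouble*, meaning that a thickened torus component of $\Sigma(R)$ has at least two frontier annuli [3].

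A *factor* of $G$ is a noncyclic, freely indecomposable free factor. Factors are malnormal, distinct factors meet trivially, and they form finitely many conjugacy classes. A *piece* for a nonabelian factor $A$ is a type $R$ with fundamental group $A$. The components of $\partial\widetilde R$ are the *planes* of $R$, and $H_F\le A$ denotes the stabilizer of a plane $F$. A plane is *free* if it does not cover a torus. A piece for a factor $A\cong\mathbf Z^2$ is a marked $T^2\times I$ with one plane declared free. There are two of these, and we regard them as not primitive shuffle equivalent.

A *model* consists of the following $G$-equivariant data:

1. a $G$-tree $T$ with finitely many orbits of edges and trivial edge stabilizers, whose nontrivial vertex stabilizers are the factors (we write $v_A$ for the vertex fixed by $A$);
2. a piece $R_A$ for each factor $A$;
3. for each oriented edge $e$ issuing from $v_A$, a free plane $d(e)$ of $R_A$, called its *label*.

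Take $\widetilde R_A$ for each $v_A$, a ball for each other vertex, and a 1-handle for each edge, with its foot in the plane $d(e)$. The quotient by $G$ is a type, which does not depend on where in its plane each foot is placed. Cutting along discs shows that every type has a model.

For factors $A\neq B$, let $\sigma_A(B)$ be the label of the first edge of $[v_A,v_B]$. The pieces and the planes $\sigma_A(B)$ depend only on the type $y$ (see Section 3.1 and Lemma 4.4). We denote them by $R^y_A$ and $\sigma^y_A(B)$.

An element $a\in H_F$ is *pinchable on $F$* if it represents a simple closed curve on $F/H_F$ and generates a maximal abelian subgroup of $A$. It is *pinchable in $R$* if it is pinchable on some plane.

THEOREM A. *Let $x,y\in\mathcal A(M)$. Some sequence of representations of type $x$ converges to a representation of type $y$ if and only if $x$ and $y$ have models on the same tree, with labels $d^x$ and $d^y$, such that for each factor $A$:*

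1. *$R^x_A$ and $R^y_A$ are primitive shuffle equivalent; and*
2. *if $A$ is nonabelian and $e$ issues from $v_A$, then a nontrivial power of an element pinchable in $R^y_A$ stabilizes both $d^x(e)$ and $d^y(e)$.*

Write $x\to y$ for this relation. By (D1) below, $U_x$ and $U_{x'}$ bump if $x\to x'$, and they bump only if $x\to y$ and $x'\to y$ for some $y$. Thus Theorem A determines exactly which components of $MP(M)$ are joined by finite chains of bumping. We do not decide which of the pairs with $x\to y$ and $x'\to y$ bump directly.

To describe the components of $AH(M)$, let $\sim$ be the smallest equivalence relation on the free planes of a piece which obeys the following rule:

$(*)$ if $a$ is pinchable on $F$ and $a^mF'\sim F'$ for some $m\neq0$, then $F\sim F'$.

This relation is $A$-invariant. Its classes are the *chambers* of the piece, and Proposition 6.1 computes them by a finite topological procedure.

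A *leap* replaces the label on one orbit of oriented edges by another plane in the same chamber. To *shuffle a piece* is to apply a primitive shuffle to it, carrying along the feet, which are first placed off the solid tori. Let $\widehat{\mathcal A}(M)$ be the quotient of $\mathcal A(M)$ by the equivalence relation these two moves generate.

THEOREM B. *The map $\Psi$ induces a bijection from the set of components of $AH(M)$ to $\widehat{\mathcal A}(M)$. Two types $x$ and $y$ with the same pieces occur in the same component if and only if $\sigma^x_A(B)\sim\sigma^y_A(B)$ for all factors $A\neq B$.*

If $\partial M$ is incompressible, the tree can be taken to be a point, and these theorems are the results of [3] combined with density. From now on $\partial M$ is compressible. Write $G$ as the free product of a free group, $t$ copies of $\mathbf Z^2$, and nonabelian factors $\pi_1(R_1),\dots,\pi_1(R_k)$.

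COROLLARY 1. *The space $AH(M)$ has finitely many components if and only if no $R_i$ has double trouble and every element of every $\mathcal A(R_i)$ has just one chamber. The number of components is then $2^t\prod_i|\widehat{\mathcal A}(R_i)|$. In particular, $AH(M)$ is connected if $G$ is a free product of cyclic groups and closed hyperbolic surface groups.*

The next two results have no counterpart for incompressible boundary.

COROLLARY 2. *The component of $AH(M)$ containing $U_y$ is open if and only if every piece of $y$ has just one chamber. If it is not open, then infinitely many other components accumulate on it, and $AH(M)$ is not locally connected. If some $R_i$ contains no essential annulus, then no component of $AH(M)$ is open.*

COROLLARY 3. *There is a manifold $M$ for which one component of $AH(M)$ contains infinitely many components of $MP(M)$, no two of which are joined by a finite chain of bumping components.*

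## 3. Preliminaries

This section collects the known results we use, together with some direct consequences.

3.1. *Deformation theory.*

(D1) $U_y\subset\Psi^{-1}(y)\subset\overline{U_y}$, so $\Psi^{-1}(y)$ is nonempty and connected. Indeed, every representation is a strong limit of geometrically finite ones [21], [23]. Strong limits preserve the type, and a geometrically finite representation of type $y$ lies in $\overline{U_y}$ [22].

(D2) For a nonabelian factor $A$, the primitive shuffle class of the type is locally constant on $\mathcal D(A)$, and these classes are finite [3, Theorem A and Proposition 7.2]. The piece $R_A$ of $\Psi(\rho)$ is the type of $\rho|_A$, since it lifts to a compact core. For $A\cong\mathbf Z^2$, the piece records the orientation of the lattice $\rho(A)$, which is also locally constant.

(D3) (Dehn filling; see [3, Theorem 10.1].) Let $\psi$ be a geometrically finite, minimally parabolic uniformization of a compact oriented manifold $\widehat M$. Let $i_n\colon\widehat M\to\widehat M(n)$ be the inclusion into the $(1,n)$-filling along a fixed set of boundary tori. For large $n$ there are such uniformizations $\psi_n$ of $\widehat M(n)$ with $\psi_n\circ(i_n)_*\to\psi$.

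(D4) (Susskind–Swarup [25].) Two geometrically finite subgroups of a Kleinian group have geometrically finite intersection. If the ambient group contains no $\mathbf Z^2$, the limit set of the intersection is the intersection of the limit sets.

In a geometrically finite uniformization of $M$, every finitely generated subgroup is geometrically finite, by a theorem of Thurston. So two finitely generated subgroups of $G$ have finitely generated intersection.

3.2. *The characteristic submanifold.* Let $R$ be hyperbolizable, with incompressible boundary and nonabelian fundamental group. We call a component of the preimage of $\Sigma(R)$ in $\widetilde R$ a *bundle*, a *solid torus* or a *thickened torus*, according to what it covers. The $I$-bundles over the annulus and the Möbius band count as solid tori. A bundle meets two planes, and a solid torus meets finitely many. We use these standard consequences of the theory in [15] and [16]; see also [12].

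(Σ1) If $g\neq1$ stabilizes distinct planes $F_1,\dots,F_j$ with $j\ge2$, then some $g$-invariant component meets all of them.

(Σ2) The stabilizer of a solid or thickened torus is maximal abelian and determines it. The torus meets every plane stabilized by a nontrivial element of this group. A nontrivial element stabilizing two bundles stabilizes a solid or thickened torus.

(Σ3) A subgroup stabilizing three planes is abelian. The number of planes stabilized by an element lying in no $\mathbf Z^2$ is bounded, unless the element is trivial.

LEMMA 3.1. *Every free plane of a nonabelian piece $R$ carries a pinchable element.*

*Proof of Lemma* 3.1. Suppose that $a\in H_F$ is simple but not pinchable. Then some $c\notin H_F$ commutes with $a$, so $a$ stabilizes $F$ and $cF$. By (Σ1), the curve is homotopic on $F/H_F$ into $\Sigma(R)$. If $R$ is not an $I$-bundle, some simple curve on $F/H_F$ does not have this property. If $R$ is an $I$-bundle, lift a two-sided nonseparating curve from the base. □

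3.3. *Sides and stiff subgroups.* Let $\theta\in\mathcal D(\pi_1(R))$ have type $R$. A compact core gives an equivariant, orientation-preserving embedding $\widetilde R\subset\mathbf H^3$, and each complementary component is bounded by one plane. Each point $z$ of the domain of discontinuity is thus cut off by a unique plane, called its *side*. The side is locally constant in $z$ and never covers a torus. It does not depend on the embedding, since cores are unique up to isotopy and a plane is determined by its stabilizer and orientation.

A subgroup of $A$ is *stiff in $R$* if it contains no nontrivial power of an element pinchable in $R$.

LEMMA 3.2. *Let $A$ be a nonabelian factor, let $\theta_n\to\theta$ in $\mathcal D(A)$, and let $K\le A$ be finitely generated and stiff in the type $R$ of $\theta$. Then $\theta(K)$ is geometrically finite, and each of its parabolics lies in a rank two abelian subgroup of $\theta(A)$. For large $n$ there are homeomorphisms $\phi_n$ of $\overline{\mathbf C}$, converging uniformly to the identity, which conjugate $\theta|_K$ to $\theta_n|_K$.*

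*Proof of Lemma* 3.2. Let $(R,P)$ be a relative compact core. The generator of a rank one cusp is the core of an annulus of $P$, so it is pinchable. This proves the assertion about parabolics.

Suppose $\theta(K)$ is geometrically infinite. By tameness [1], [9] and the covering theorem [10], $K$ contains a finite index subgroup of a conjugate of $\pi_1(S)$, for some component $S$ of $\partial R-P$. But $\pi_1(S)$ contains a pinchable element: a boundary curve if $S$ has one, and otherwise an element given by Lemma 3.1. This contradicts stiffness.

Finally, the parabolics of $\theta(K)$ remain parabolic under $\theta_n$, so Marden's stability theorem [20] supplies $\phi_n$. For abelian $K$ the maps can be written down directly. □

3.4. *Geometric convergence.* Given $\rho_n\to\rho$ in $\mathcal D(G)$, we always pass to a subsequence so that $\rho_n(H)$ converges geometrically, to a group $\widehat H$, for every finitely generated $H\le G$. The group $\widehat G$ is discrete and torsion-free. Each $\hat g\in\widehat G$ is the limit of $\rho_n(g_n)$ for a sequence $g_n$ which is unique apart from finitely many terms [17]. Consequently, $\hat g\in\widehat H$ exactly when $g_n\in H$ eventually, and two elements of $\widehat G$ commute exactly when their sequences eventually commute.

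The next statement is contained in the proof of [3, Theorem A].

LEMMA 3.3. *Let $W$ be hyperbolizable with incompressible boundary and nonabelian fundamental group $D$. Suppose that $\theta_n\to\theta$ in $\mathcal D(D)$, that $\theta$ has type $W$, and that $\theta_n(D)\to\widehat D$ geometrically. Assume that every parabolic of $\theta(D)$ which stabilizes two planes has the same centralizer in $\theta(D)$ as in $\widehat D$. Then some compact core of $\mathbf H^3/\theta(D)$ embeds in $\mathbf H^3/\widehat D$.*

*Proof of Lemma* 3.3. We use the notation of [3, Section 8]. The core $M_1$ built there consists of submanifolds $Y_j$, obtained by splitting along essential annuli which end on cusps, together with collars of subsurfaces $C_k$ of the cusp boundaries $Q_k$. It is shown there that the covering map embeds the $Y_j$ disjointly and takes distinct cusps to distinct cusps. It also embeds $Q_k$, unless $Q_k$ is an annulus covering a torus. In that case our hypothesis says that no essential annulus ends on $Q_k$. Then $C_k$ is the single annulus $Q_k\cap\bigcup Y_j$, which embeds. Hence $M_1$ embeds. □

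## 4. Limit sets in the geometric limit

In this section we locate the limit sets of the groups $\widehat H$ relative to those of the algebraic limit. Fix $\rho_n\to\rho$ in $\mathcal D(G)$. Let $(G_0,H)$ be a pair of one of two kinds:

- $G_0=G$, and $H$ is a nonabelian factor;
- $G_0$ is a nonabelian factor, and $H$ is the stabilizer of a free plane of some piece for it.

We write $\Lambda$, $\Omega$ and $\mathrm{CH}$ for the limit set, the domain of discontinuity and the convex hull of the limit set. The passage from injectivity bounds to convergence of limit sets in the first lemma goes back to [18].

LEMMA 4.1. *The sets $\Lambda(\rho_nH)$ converge to $\Lambda(\widehat H)$, which is connected. There is a constant $L$ such that every point of $\mathrm{CH}(\widehat H)$ is moved at most $L$ by a nontrivial element of $\widehat H$.*

*Proof of Lemma* 4.1. The manifolds $\mathbf H^3/\rho_n(H)$ have finitely many homeomorphism types. Bowditch [5, Theorem 0.1] bounds the radius of an embedded ball in the convex core in terms of the homeomorphism type. The boundary of the core is an incompressible hyperbolic surface of bounded area, so the injectivity radius is bounded along it too. Thus there is a constant $L$ which works for all the groups $\rho_n(H)$.

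Every point of $\Lambda(\widehat H)$ is a limit of points of $\Lambda(\rho_nH)$, so the bound passes to $\mathrm{CH}(\widehat H)$. If $z$ is any accumulation point of the sets $\Lambda(\rho_nH)$, the bound for $\widehat H$ likewise holds along a geodesic ending at $z$. This forces $z\in\Lambda(\widehat H)$. Finally, each $\Lambda(\rho_nH)$ is connected, because $H$ is freely indecomposable. □

LEMMA 4.2. *The sets $\rho(u)\mathrm{CH}(\widehat H)$, indexed by $uH\in G_0/H$, form a locally finite family.*

*Proof of Lemma* 4.2. Otherwise there are distinct cosets $u_jH$ whose hulls contain complete geodesics converging to a geodesic $\ell$. Only finitely many elements of $\widehat G$ move a given point of $\ell$ at most $L+1$. After passing to a subsequence, one element $\hat g\neq1$ therefore lies in all the groups $\rho(u_j)\widehat H\rho(u_j)^{-1}$. For any $N$ and all large $n$, we then have $g_n\in u_jHu_j^{-1}$ for all $j\le N$. This is impossible if $H$ is a factor.

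If $H$ is a plane stabilizer, (Σ3) shows that $g_n$ lies in a $\mathbf Z^2$, so $\hat g$ is parabolic. Choose a point of $\ell$ which is moved more than $L+1$ by every nontrivial element of $\widehat G$ commuting with $\hat g$, and repeat the argument there. We obtain $\hat g'$, not commuting with $\hat g$, in infinitely many of the same groups. For large $n$, the noncommuting elements $g_n$ and $g_n'$ stabilize three common planes, contrary to (Σ3). □

LEMMA 4.3. *Let $B\le G_0$ be a nonabelian factor, and let $\Delta$ be a component of $\Omega(\rho B)$ with stabilizer $J\le B$. Suppose that every parabolic of $\rho(H\cap J)$ lies in a rank two abelian subgroup of $\rho(G)$. Then $\Lambda(\widehat H)\cap\Delta$ is compact modulo $\rho(H\cap J)$.*

*Proof of Lemma* 4.3. We may assume that $\Lambda(\widehat H)$ has a point outside $\Delta$. The same then holds for its translates by $J$. By Ahlfors' finiteness theorem, $\Delta/\rho(J)$ has finite type.

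Let $c\in J$ represent a puncture. Its centralizer in $G$ is cyclic. Normalize so that $\rho(c)(z)=z+1$ and $\{\operatorname{Im}z>0\}\subset\Delta$. If $u\in J$ and $\rho(u)\Lambda(\widehat H)$ meets $\{\operatorname{Im}z>r\}$, then its hull contains a point of height at least $r/2$. For large $r$, every element of $\widehat G$ moving such a point at most $L$ commutes with $\rho(c)$. By Lemma 4.1, $uHu^{-1}$ would then contain a nontrivial power of $c$, contrary to hypothesis.

So there is a compact set $Q\subset\Delta$ into which $J$ moves each point of $\Lambda(\widehat H)\cap\Delta$. The geodesics from $Q$ to $\overline{\mathbf C}-\Delta$ all meet one compact subset of $\mathbf H^3$. By Lemma 4.2, the elements $u\in J$ for which $\rho(u)\Lambda(\widehat H)$ meets $Q$ lie in finitely many cosets of $H\cap J$. The lemma follows. □

For $b\neq1$, let $z_b(\rho)$ be the attracting or parabolic fixed point of $\rho(b)$. It depends continuously on $\rho\in\mathcal D(G)$.

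LEMMA 4.4. *Let $A\neq B$ be factors with $A$ nonabelian, and let $1\neq b\in B$. Then $z_b(\rho)\notin\Lambda(\widehat A)$, and its side for $\rho|_A$ is the plane $\sigma_A(B)$ of any model of $\Psi(\rho)$. If $B$ is also nonabelian, then $\Lambda(\widehat A)$ lies in one component of $\Omega(\rho B)$.*

*Proof of Lemma* 4.4. Suppose $z_b(\rho)\in\Lambda(\widehat A)$. If $\rho(b)$ is loxodromic, the sets $\rho(b^{-j})\mathrm{CH}(\widehat A)$, $j\ge0$, all meet one compact set, contrary to Lemma 4.2. If $\rho(b)$ is parabolic, apply Lemma 4.1 deep in a horoball at $z_b(\rho)$. It gives a nontrivial element of $A$ commuting with $b$, which is impossible.

Next, embed the simply connected manifold built from a model equivariantly in $\mathbf H^3$. Then $\widetilde R_B$ lies beyond the plane $\sigma_A(B)$ and accumulates at $z_b(\rho)$. This identifies the side.

If $B$ is nonabelian, the first assertion with $A$ and $B$ exchanged shows that $\Lambda(\widehat A)$ meets some component $\Delta$ of $\Omega(\rho B)$. The intersection is compact by Lemma 4.3, and $\Lambda(\widehat A)$ is connected. Hence $\Lambda(\widehat A)\subset\Delta$. □

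## 5. Comparing models

Here we show that the pieces and the planes $\sigma_A(B)$ determine a type, and we give a criterion for two types to have models on one tree. The first argument uses Stallings' folds [24].

The following operations, performed equivariantly, do not change the type of a model.

- Subdivide an edge.
- Collapse an edge joining a vertex with trivial stabilizer to a vertex in another orbit. The edges at the former vertex inherit the label of the collapsed edge, if it has one.
- Slide an edge over an edge of another orbit issuing from the same vertex, provided they have the same label or no label there. This is a handle slide.

Vertices of valence one can be removed by collapsing. If $G$ has a factor, every branch of the resulting tree contains some $v_B$. If $G$ has no factor, then $M$ is a handlebody, there is only one type, and all our assertions are immediate.

LEMMA 5.1. *Let $x$ and $y$ have the same pieces. If $\sigma^x_A(B)\sim\sigma^y_A(B)$ for all $A\ne B$, then $x$ and $y$ are related by finitely many leaps. If these planes are always equal, then $x=y$.*

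*Proof of Lemma* 5.1. Fix a model of $y$ with tree $T'$ and labels $d'$, having no vertices of valence one. Consider pairs consisting of a model $(T,d)$ of a type related to $x$ by leaps, and an equivariant map $f\colon T\to T'$ taking vertices to vertices and edges to edges or vertices. Such pairs exist after subdivision. Choose one with the fewest orbits of edges. Then $T$ has no vertex of valence one. Leaps preserve the chamber of each $\sigma_A(B)$, so the hypothesis holds for $(T,d)$.

Suppose $f$ collapses an edge $[u,w]$. Its endpoints cannot both have nontrivial stabilizer. Nor can $w=gu$, since $g$ would then fix $f(u)$, so lie in a factor, and so move $u$ an even distance. We could therefore collapse this edge, contrary to minimality.

Suppose that two edges $e_1,e_2$ issuing from a vertex $u$ have the same image. They lie in different orbits, since $T'$ has trivial edge stabilizers. If they have no label or the same label, slide $e_2$ over $e_1$. The new edge is collapsed by $f$, which is again a contradiction. In particular, $f$ is locally injective at vertices with trivial stabilizer.

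Now let $e$ issue from $v_A$, and let $v_B$ be a nearest vertex with nontrivial stabilizer in the branch of $e$. Then $f$ embeds $[v_A,v_B]$, so the hypothesis gives $d(e)\sim d'(f(e))$. Two edges at $v_A$ with the same image thus have labels in one chamber. A leap makes their labels equal, which we have excluded.

Hence $f$ is an embedding, and it is onto since $T'$ is minimal. Finitely many leaps now change $d$ into $d'$. For the second assertion, repeat the proof with equality in place of $\sim$. □

Given types $x$ and $y$, say that a factor $A$ *separates* two other factors $B$ and $C$ if $\sigma^x_A(B)\neq\sigma^x_A(C)$ or $\sigma^y_A(B)\neq\sigma^y_A(C)$.

LEMMA 5.2. *Suppose that whenever $A$ separates $B$ and $C$, the factor $B$ does not separate $A$ and $C$. Then $x$ and $y$ have models on one tree without vertices of valence one.*

*Proof of Lemma* 5.2. Not being separated by $A$ is an equivalence relation on the other factors. Only finitely many factors separate a given pair. With the hypothesis, this says that the factors form a discrete pretree. Call a maximal set of pairwise unseparated factors a *star*. The incidence graph of factors and stars is then a $G$-tree $\mathcal T$, in which separation has its usual meaning [4, Section 3].

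Take a copy $\{s\}\times T^y$ of the tree of a model of $y$ for each star $s$. Identify $(s,v_A)$ with $(s',v_A)$ whenever $A\in s\cap s'$. The result is a tree on which $G$ acts diagonally with trivial edge stabilizers. For $A\in s$, the vertex $(s,v_A)$ has stabilizer $A$. For $B\notin s$, the stabilizer of $(s,v_B)$ fixes the segment from $s$ to $B$ in $\mathcal T$. It therefore lies in two distinct factors and is trivial.

Let $T$ be the minimal invariant subtree. It has finitely many orbits of edges and contains the vertex fixed by each factor. By construction, $\sigma^x_A$ and $\sigma^y_A$ are constant on each branch at the vertex fixed by $A$, so they define two labellings of $T$. By Lemma 5.1, these are models of $x$ and $y$. □

## 6. Chambers and barriers

We now describe the chambers of a nonabelian piece $R$ topologically. A *barrier* in $R$ is a compact, connected, irreducible submanifold $W\subset\operatorname{int}R$ with these properties:

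- $\pi_1(W)$ is nonabelian and $\partial W$ is incompressible in $R$;
- $W$ misses the primitive solid torus components of $\Sigma(R)$;
- the stabilizers in $\pi_1(W)$ of any two distinct planes of $W$ intersect in a group which is stiff in $R$.

A barrier is hyperbolizable, since it lifts to a compact core of a cover of $R$.

PROPOSITION 6.1. *There is a finite, possibly empty, union $\mathcal W$ of disjoint barriers such that two free planes of $R$ lie in the same chamber if and only if they lie in the same component of $\widetilde R-\widetilde{\mathcal W}$.*

*Proof of Proposition* 6.1. Begin with $\mathcal W$ equal to the complement of a collar of $\partial R$, and call the components of $\widetilde R-\widetilde{\mathcal W}$ *regions*. We shrink $\mathcal W$ while preserving two properties:

(i) free planes in the same region lie in the same chamber;

(ii) each region contains a free plane or is a collar of a plane covering a torus.

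Suppose that $W$ is a component of $\mathcal W$, that $X$ is a component of $\Sigma(W)$, and that a lift $\widetilde X$ is stabilized by a nontrivial power of an element $a$ pinchable on a plane $F$ of $R$. No nontrivial power of $a$ lies in a $\mathbf Z^2$, so $X$ is not a thickened torus. Hence $\widetilde X$ abuts finitely many regions, and some $a^m\neq1$ preserves each of them. By (ii), each contains a free plane $F'$. By (i), $a^mF'\sim F'$, so $F'\sim F$ by $(*)$. Removing $X$ from $W$ therefore preserves (i) and (ii).

Next cut what remains of $W$ along discs until its boundary is incompressible. The resulting components are irreducible and $\pi_1$-injective in $R$. Discard the balls and thickened tori, and remove a boundary collar from the others. Cutting along discs and discarding balls joins no two regions. A discarded thickened torus has a collar of a boundary torus of $R$ on one side, so discarding it joins no two free planes. Thus (i) and (ii) persist.

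In the first step, remove all the primitive solid torus components of $\Sigma(R)$ at once. Their cores are pinchable, so this is permitted. Then repeat the step as long as possible.

If the process did not stop, we would obtain nested components $W_1\supset W_2\supset\cdots$, each arising from the preceding one by a step. Their boundaries are disjoint incompressible surfaces. By Haken finiteness, for large $i$ every component of $W_i-\operatorname{int}W_{i+1}$ is a product. Each meets $\partial W_{i+1}$, and by (ii) each meets $\partial W_i$. So they form a collar of $\partial W_i$. This collar contains the essential submanifold $X$ removed from $W_i$, which is impossible.

When the process stops, every component is a barrier, by (Σ1). It remains to prove the converse of (i), and for this it suffices to check that lying in the same region obeys $(*)$. Suppose $a$ is pinchable on $F$ and $a^m\ne1$ preserves a region not containing $F$. Then $a^m$ fixes the segment between the two regions in the tree dual to $\partial\widetilde{\mathcal W}$. So it stabilizes two planes of a lifted barrier, contradicting stiffness. □

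LEMMA 6.2. *Let $W$ be a barrier in $R$, and let $D$ be the stabilizer of a lift $\widetilde W$. Suppose $\theta\in\mathcal D(A)$ has a type $R'$ which is primitive shuffle equivalent to $R$. Then $\theta|_D$ has type $W$, and every subgroup of $D$ which is stiff in $R$ is stiff in $R'$.*

*Proof of Lemma* 6.2. A primitive shuffle $s\colon R\to R'$, with solid tori $\mathcal V$ and $\mathcal V'$, embeds $W$ in $R'$ preserving orientation. The image lifts to a compact core for $\theta|_D$.

Let $a$ be pinchable in $R'$, with a nontrivial power in $D$. Then $a$ fixes a vertex of the tree dual to the lifts of the frontier of $\mathcal V'$. Put the curve representing $a$ in minimal position with respect to the boundaries of the frontier annuli. Each lifted annulus meets a plane in at most one line. If the curve met the annuli, its lift would cross a bi-infinite sequence of distinct lifted annuli, and $a$ would have an axis in the tree. So the curve can be isotoped off $\mathcal V'$. It is then the image of a simple curve on $\partial R$, and $a$ is pinchable in $R$. □

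## 7. The invariance of chambers

This section proves the necessity of the condition in Theorem B.

THEOREM 7.1. *If $x$ and $y$ have the same pieces and occur in the same component of $AH(M)$, then $\sigma_A^x(B)\sim\sigma_A^y(B)$ for all factors $A\neq B$.*

*Outline of the proof.* We follow the side of a barrier on which a fixed point of $B$ lies. Along a convergent sequence this side can change, but it is joined to the limiting side by a chain of planes of bounded length. If two sequences had the same sides and different limiting sides, their chains would close up to form a polygon. Thinness of the polygon expresses a new element of a geometric limit as a bounded product of elements of stiff subgroups, which is impossible. So having the same side is a closed relation, and a lemma of general topology finishes the proof.

LEMMA 7.2. *Let $\theta_n\to\theta$ in $\mathcal D(A)$, and let $H\le A$ be a closed hyperbolic surface group. Let $K_1,\dots,K_m\le H$ be finitely generated and stiff in the type of $\theta$. If $h_n\in K_1\cdots K_m$ and $\theta_n(h_n)$ is bounded, then $h_n$ has a constant subsequence.*

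*Proof of Lemma* 7.2. We use induction on $m$, the case $m=0$ being trivial. Let $A$ act on $\mathbf H^3$ through $\theta$, and fix $o\in\mathbf H^3$. Choose factorizations $h_n=k_{1,n}\cdots k_{m,n}$ minimizing $\sum_i d(o,k_{i,n}o)$. If some $k_{i,n}$ has a constant subsequence, move it to the right by conjugating the later subgroups, and apply induction. Otherwise, pass to a subsequence so that $k_{i,n}o\to p_i$ and $k_{i,n}^{-1}o\to q_i$, with $p_i,q_i\in\overline{\mathbf C}$.

We claim that $q_i\neq p_{i+1}$. Suppose both equal $p$, and put $\xi_n=k_{i,n}^{-1}o$ and $\xi'_n=k_{i+1,n}o$. For $u\in K_i\cap K_{i+1}$ we may replace the two terms by $k_{i,n}u$ and $u^{-1}k_{i+1,n}$. Minimality gives
$$d(uo,\xi_n)+d(uo,\xi'_n)\ \ge\ d(o,\xi_n)+d(o,\xi'_n).\tag{1}$$
By Lemma 3.2 and (D4), $p$ is a conical or parabolic limit point of $K_i\cap K_{i+1}$.

If $p$ is conical, choose $u$ so that $uo$ lies strictly inside the horosphere at $p$ through $o$. Then (1) fails for large $n$.

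If $p$ is parabolic, normalize so that $p=\infty$, the point $o$ lies above $0$, and $K_i\cap K_{i+1}$ contains $z\mapsto z+1$. Since $p$ is a rank one cusp of two geometrically finite groups, the points $\xi_n$ and $\xi_n'$ have bounded heights and bounded imaginary parts. Their real parts therefore tend to infinity in absolute value. Let $u$ translate by the integer nearest to whichever real part is smaller in absolute value. The distance formula
$$\cosh d\big((w,r),(w',r')\big)=\frac{|w-w'|^2+r^2+r'^2}{2rr'}$$
shows that one distance decreases by an amount tending to infinity, while the other increases by a bounded amount. Again (1) fails, and the claim follows.

By Lemma 3.2, $\theta_n(k_{i,n})$ is conjugate to $\theta(k_{i,n})$ by homeomorphisms tending to the identity. It therefore converges to the constant $p_i$, locally uniformly off $q_i$. By the claim, $\theta_n(h_n)$ converges to $p_1$ locally uniformly off $q_m$. This contradicts boundedness. □

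Fix a nonabelian factor $A$, a piece $R$ for $A$, and a lifted barrier $\widetilde W\subset\widetilde R$ with stabilizer $D$. Fix also a nontrivial element $b$ of another factor. Let $\mathcal C\subset\mathcal D(G)$ consist of the representations whose piece for $A$ is primitive shuffle equivalent to $R$. It is open and closed by (D2). For $\rho\in\mathcal C$, let $\tau(\rho)$ be the plane of $W$ which is the side of $z_b(\rho)$ for $\rho|_D$. This is defined by Lemmas 4.4 and 6.2.

PROPOSITION 7.3. *Suppose that $\rho_n\to\rho$ and $\rho'_n\to\rho'$ in $\mathcal C$, and that $\tau(\rho_n)=\tau(\rho'_n)$ for all $n$. Then $\tau(\rho)=\tau(\rho')$.*

*Proof of Proposition* 7.3. Put $E=\tau(\rho)$ and $E'=\tau(\rho')$, and suppose $E\neq E'$. In this proof, planes are planes of $W$ and stabilizers are taken in $D$. We pass to subsequences freely.

*An embedded core.* Suppose that $c\in D$ stabilizes two planes and $\rho(c)$ is parabolic. By Lemmas 6.2 and 3.2, the centralizer of $c$ in $A$ has rank two. Its images under $\rho_n$ are lattices converging to its image under $\rho$. Hence the centralizer of $\rho(c)$ in $\widehat D$ lies in $\rho(D)$.

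By Lemma 3.3, a compact core for $\rho|_D$ embeds in $\mathbf H^3/\widehat D$, with image $Z$. Its $\rho(D)$-invariant lift $\widetilde Z$ is a copy of $\widetilde W$, and the $\widehat D$-translates of $\widetilde Z$ are disjoint and locally finite. Let $f_n$ be the approximating embeddings given by geometric convergence. For large $n$, $f_n(Z)$ is a compact core of $\mathbf H^3/\rho_n(D)$ with the marking $\rho_n|_D$ [3, Lemmas 3.5 and 3.6]. Its full preimage $\widetilde Z_n$ is again a copy of $\widetilde W$.

*Chains of planes.* The sets $\widetilde Z_n$ lie within uniformly bounded distance of $\mathrm{CH}(\rho_nA)$. By Lemmas 4.1 and 4.4, some open half-ball neighborhood $Q$ of $z_b(\rho)$ misses $\widehat D\widetilde Z$, and misses $\widetilde Z_n$ for large $n$.

Choose a compact path $\gamma$ in $\mathbf H^3$ from $\widetilde Z$ to $Q$ which meets $\widetilde Z$ only at its initial point and is transverse to the boundaries of the translates. It starts on $E$. It then passes through translates $\hat g_1\widetilde Z,\dots,\hat g_j\widetilde Z$, entering the $i$th through a plane $\hat g_iP_i$ and leaving through $\hat g_iP'_i$. Write $\hat g_i=\lim\rho_n(g_{i,n})$ with $g_{i,n}\in D$. Since $\hat g_i\notin\rho(D)$, the sequence $g_{i,n}$ has no constant subsequence.

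For large $n$, the path $\widetilde f_n(\gamma)$ meets $\widetilde Z_n$ in just the corresponding arcs and ends in $Q$, which contains $z_b(\rho_n)$. Each component of $\mathbf H^3-\widetilde Z_n$ is bounded by one plane. Therefore
$$E=g_{1,n}P_1,\qquad g_{i,n}P'_i=g_{i+1,n}P_{i+1},\qquad g_{j,n}P'_j=\tau(\rho_n).$$
If $j=0$, this reads $E=\tau(\rho_n)$.

Follow this chain by the reverse of the chain for $\rho'_n$, and discard everything before the last occurrence of $E$. After renumbering, we have planes $E=E_{0,n},E_{1,n},\dots,E_{l,n}=E'$ with
$$E_{i-1,n}=g_{i,n}P_i,\qquad E_{i,n}=g_{i,n}P_i'\neq E\qquad(1\le i\le l).$$
Multiplying $g_{1,n}$ on the right by a constant, and adjusting $P_1$ and $P_1'$, we may assume that $h_n=g_{1,n}$ lies in the hyperbolic surface group $H=H_E$. The sequence $h_n$ has no constant subsequence, and one of the sequences $\rho_n(h_n)$ and $\rho'_n(h_n)$ is bounded.

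*A thin polygon.* Now let $D$ act on $\mathbf H^3$ by a fixed geometrically finite, minimally parabolic uniformization of $W$. Realize $\widetilde W$ as a neighborhood of the convex hull with disjoint open horoballs removed, so that the planes covering tori are horospheres. Consider a segment whose endpoints are within bounded distance of a plane $P$. Any point outside the horoballs which is within bounded distance of the segment is within bounded distance of $P$. This follows from convexity if $P$ is a horosphere, and from geometric finiteness of $H_P$ otherwise.

Fix $o\in\widetilde W$, and consider the geodesic polygon with vertices $g_{1,n}o,\dots,g_{l,n}o,o$. For $1\le i\le l$, the endpoints of its $i$th side are within bounded distance of $E_{i,n}$. The remaining side $[o,h_no]$ has endpoints within bounded distance of $E$. It is covered by at most $l$ intervals, each within bounded distance of another side.

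Cut $[o,h_no]$ at the ends of these intervals. Replace each cut point inside a horoball by the two points where $[o,h_no]$ crosses its boundary. This divides the side into a bounded number $m$ of segments. Both ends of the $i$th segment are within bounded distance of $E$ and of one plane $S_{i,n}\neq E$, which is either a horosphere or a plane of the chain.

Choose $1=u_{0,n},u_{1,n},\dots,u_{m,n}=h_n$ in $H$ with $u_{i,n}o$ within bounded distance of the $i$th cut point. The planes are locally finite, so we may assume that $S_i=u_{i-1,n}^{-1}S_{i,n}$ and $u_{i,n}^{-1}S_{i,n}$ do not depend on $n$. Then $S_i\neq E$, and $u_{i-1,n}^{-1}u_{i,n}$ lies in a fixed coset $(H\cap H_{S_i})c_i$ with $c_i\in H$. Multiplying and moving the constants to the right gives
$$h_n\in K_1\cdots K_m\,c,$$
where $c\in H$ and each $K_i$ is the intersection of $H$ with the stabilizer of a plane other than $E$. By Lemma 6.2, the $K_i$ are stiff in the types of both $\rho|_A$ and $\rho'|_A$. This contradicts Lemma 7.2. □

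The next lemma is a form of the classical normality of Hausdorff $k_\omega$-spaces.

LEMMA 7.4. *Let $\mathcal C$ be a locally compact, $\sigma$-compact metrizable space, and let $\tau$ map $\mathcal C$ to a countable set. If $\{(p,q):\tau(p)=\tau(q)\}$ is closed, then $\tau$ is constant on connected subsets.*

*Proof of Lemma* 7.4. Suppose $\tau(p)\neq\tau(q)$. Exhaust $\mathcal C$ by compact sets $\mathcal C_i\subset\operatorname{int}\mathcal C_{i+1}$ with $p,q\in\mathcal C_1$. Give $\tau(\mathcal C_i)$ the quotient topology from $\mathcal C_i$. It is compact Hausdorff because the relation is closed, so it embeds as a closed subspace of $\tau(\mathcal C_{i+1})$.

Repeated use of Tietze's theorem gives a real function $u$ on $\tau(\mathcal C)$, continuous on each $\tau(\mathcal C_i)$, with $u(\tau(p))=0$ and $u(\tau(q))=1$. Then $u\circ\tau$ is continuous and has countable image. So no connected set contains both $p$ and $q$. □

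*Proof of Theorem* 7.1. Suppose that $\sigma^x_A(B)\not\sim\sigma^y_A(B)$. Then $A$ is nonabelian, and by Proposition 6.1 some lifted barrier $\widetilde W$ separates these planes. Choose $1\neq b\in B$, and define $\mathcal C$ and $\tau$ as above. By Lemma 4.4, $\tau$ takes different values on representations of types $x$ and $y$.

The set $\mathcal C$ is closed in the representation variety, so Proposition 7.3 and Lemma 7.4 apply. The preimage in $\mathcal D(G)$ of the component containing $x$ and $y$ is connected and lies in $\mathcal C$. Hence $\tau$ is constant on it, a contradiction. □

## 8. Wrapping the feet of 1-handles

One construction supplies all the convergent sequences we need. It extends those of [2] and [3, Sections 9–11] by wrapping feet, as well as annuli, around drilled curves.

A *primitive system* in a nonabelian piece is a finite union $\mathcal V$ of disjoint solid tori whose fundamental groups are pairwise nonconjugate maximal abelian subgroups. We require the frontier of each torus $V$ to be a nonempty union of properly embedded annuli carrying $\pi_1(V)$. The annuli need not be essential.

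PROPOSITION 8.1. *Fix a model of $y$, with tree $T$ and labels $d$, and an integer $m\geq1$. For one $A$ in each conjugacy class of nonabelian factors, let $s\colon R_A\to R'_A$ be a homotopy equivalence to another piece. Suppose that $s^{-1}(\mathcal V')=\mathcal V$ for primitive systems $\mathcal V$ and $\mathcal V'$, and that $s$ is an orientation-preserving homeomorphism between the closures of their complements. For one edge $e$ in each $A$-orbit at $v_A$, let $F'_e$ be a free plane of $R'_A$ satisfying one of the following:*

(a) *$\widetilde s$ takes a point of $d(e)-\widetilde{\mathcal V}$ into $F'_e$;*

(b) *$d(e)$ meets a component $\widetilde V$ of $\widetilde{\mathcal V}$, with stabilizer $\langle a_e\rangle$, and $F'_e$ meets a component of $\widetilde R'_A-\widetilde{\mathcal V}'$ adjacent to the corresponding component $\widetilde V'$.*

*Then there is a sequence $\rho_n\to\rho$ with $\Psi(\rho)=y$ such that $\Psi(\rho_n)$ has a model on $T$ with nonabelian pieces $R'_A$ and the same abelian pieces as $y$. Its label on $e$ is $F'_e$ in case* (a), *and lies in $\langle a_e^m\rangle F'_e$ in case* (b).

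*Proof of Proposition* 8.1. We work first with one piece, and drop the subscript $A$. Let $\widehat R$ be $R'$ with open neighborhoods of the cores of $\mathcal V'$ removed. It is irreducible, and its group is obtained from $A$ by amalgamating a peripheral $\mathbf Z^2$ along each $\pi_1(V')$. These cyclic groups form a malnormal family, so $\widehat R$ is atoroidal.

*An immersion.* Place each foot of kind (a) at the given point. Place each foot of kind (b) at the tip of a finger growing from $V\cap\partial R$. We define an immersion $\phi$ of $R$, with its fingers, into $\widehat R$. Off $\mathcal V$ and the fingers, let $\phi=s$.

Write $V=S^1\times D^2$, so that the frontier annuli correspond to arcs of $\partial D^2$. Choose a further arc $I$ for each finger on $V$, with all arcs disjoint, and put the base of the finger in $S^1\times I$. The drilled torus $V'$ is the product of $S^1$ with an annulus, whose universal cover is a strip $\Pi$. The frontier annuli of $V'$ give a periodic sequence of arcs along one edge of $\Pi$.

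Assign a frontier annulus of $V'$ to each chosen arc of $\partial D^2$. For a frontier arc, use $s$. For a finger, use the annulus leading to the component in (b). Choose distinct lifts of the assigned arcs which occur along $\Pi$ in the order in which the original arcs occur around $\partial D^2$. Embed $D^2$ in $\Pi$, preserving orientation and taking each arc to its chosen lift.

Since $s$ preserves the orientations of the frontier annuli and the direction of $S^1$, it preserves the directions of the frontier arcs. The product of our embedding with $S^1$ therefore defines, after an isotopy, an extension of $\phi$ over $V$. Send each finger along a thin embedded tube in $\overline{R'-\mathcal V'}$ ending on $\partial R'$, chosen so that one lift runs from $\widetilde V'$ to $F'_e$. We may assume that the images of all the feet are disjoint.

The lift of $\phi$ to universal covers is injective. Indeed, both covers are trees of spaces glued along lifts of the frontier annuli. The lift embeds each vertex space and is locally injective on the trees. Different fingers enter different vertex spaces outside the image subtree, and the lifts of any one finger are disjoint.

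*The limit.* Join the manifolds $\widehat R$, the abelian pieces and the balls by the same 1-handles as in the manifold $M_y$ of the model, using the images of the feet. The result $\widehat M$ is irreducible and atoroidal. By Thurston's theorem it has a geometrically finite, minimally parabolic uniformization $\psi$.

Extend $\phi$ by the identity to $M_y\to\widehat M$. The same argument, now with the trees dual to the handles, shows that this map lifts to an orientation-preserving embedding of universal covers. Thus $\rho=\psi\circ\phi_*$ is discrete and faithful, and has type $y$.

*The approximates.* Perform $(1,n)$-filling on each new torus, with the longitude parallel to the frontier annuli. Twisting along annuli from the new tori to $\partial R'$ gives homeomorphisms $\eta_n\colon\widehat R(n)\to R'$ which are the identity off $\mathcal V'$ and on the feet. Apart from the fingers, $\eta_ni_n\phi$ is a homotopy equivalence which takes $\mathcal V$ into $\mathcal V'$ and agrees with $s$ elsewhere [3, Lemma 5.2]. By [3, Lemma 7.1], two such maps differ, up to homotopy relative to $\overline{R-\mathcal V}$, by Dehn twists about the frontier annuli. Absorb these twists into $\eta_n$.

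The $A$-equivariant lift of $\eta_ni_n\phi$ now agrees with $\widetilde s$ off $\widetilde{\mathcal V}$ and the fingers, and takes each $\widetilde V$ into $\widetilde V'$. So it takes the foot of $e$ into $F'_e$ in case (a), and into some $a_e^{k_n}F'_e$ in case (b).

Pass to a subsequence on which each $k_n$ has a constant residue $j$ modulo $m$. Attach the handle of $e$ at the $a_e^{-j}$-translate of the chosen foot instead. This does not change $y$, since $a_e$ stabilizes $d(e)$, and it makes every $k_n$ divisible by $m$.

The maps $i_n\phi\colon M_y\to\widehat M(n)$ are homotopy equivalences, because they are so on each piece and they match the handles. By (D3), the representations $\rho_n=\psi_n\circ(i_n\phi)_*$ have the required types and converge to $\rho$. □

Fix a model and an edge $e$ at $v_A$, with $A$ nonabelian. Let $y(F)$ be the type obtained by giving $e$ the label $F$, equivariantly.

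COROLLARY 8.2. *If $a$ is pinchable on $F$, then for any free plane $F'$ and any $m\geq1$, the set $\Psi^{-1}(y(F))$ meets the closure of $\bigcup_{j\in\mathbf Z}\Psi^{-1}(y(a^{mj}F'))$. Types related by a leap, or by shuffling a piece, occur in the same component of $AH(M)$.*

*Proof of Corollary* 8.2. For the first assertion, take $s$ to be the identity and $\mathcal V$ a regular neighborhood of the boundary curve representing $a$. Then $\widetilde R-\widetilde{\mathcal V}$ is connected and meets every plane. So (b) holds for $e$ and $F'$. Use (a) for all other edges.

Write $F\approx F'$ if $y(gF)$ and $y(gF')$ occur in the same component for every $g\in A$. By (D1) this is an $A$-invariant equivalence relation. Components are closed, so the first assertion, applied to the conjugates of $a$, shows that $\approx$ obeys $(*)$. Hence $F\sim F'$ implies $F\approx F'$, which deals with leaps.

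For shuffles, apply Proposition 8.1 with every edge of kind (a). □

## 9. Changes of type and components

We can now prove the two main theorems.

*Proof of Theorem* A. *Necessity.* Let $\rho_n\to\rho$ with $\Psi(\rho_n)=x$ and $\Psi(\rho)=y$. By (D1) we may assume that $\rho_n\in U_x$, so the $\rho_n$ are geometrically finite and quasiconformally conjugate to one another. Condition 1 follows from (D2).

*A common tree.* We verify the hypothesis of Lemma 5.2. Suppose that $A$ separates $B$ and $C$, and that $B$ separates $A$ and $C$. Then $A$ and $B$ are nonabelian. The two separations cannot come from the same type, as that type has a tree. By symmetry we may assume
$$\sigma^x_A(B)\neq\sigma^x_A(C)\quad\text{and}\quad\sigma^y_B(A)\neq\sigma^y_B(C).$$

Choose nontrivial $b\in B$ and $c\in C$. By Lemma 4.4, $\Lambda(\widehat A)$ lies in one component of $\Omega(\rho B)$, and $z_c(\rho)$ lies in a different component $\Delta'$. The connected set $\Delta'\cup\Lambda(\rho B)$ therefore joins $z_b(\rho)$ to $z_c(\rho)$ in $\Omega(\widehat A)$. By Lemma 4.1, $z_b(\rho_n)$ and $z_c(\rho_n)$ lie in one component of $\Omega(\rho_nA)$ for large $n$. Thus $\sigma_A^x(B)=\sigma_A^x(C)$, a contradiction.

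So $x$ and $y$ have models on a common tree, in which every branch contains some $v_B$.

*The labels.* Fix a nonabelian $A$ and another factor $B$, and put $F=\sigma^y_A(B)$ and $F'=\sigma^x_A(B)$. We must show that $H_F\cap H_{F'}$ is not stiff in $R^y_A$.

Let $1\neq b\in B$. Let $\Delta$ be the component of $\Omega(\rho A)$ containing $z_b(\rho)$, and let $J\le H_F$ be its stabilizer. Put $H=H_{F'}$ and $K=H\cap J$, and suppose that $K$ is stiff. Let $\phi_n$ be the conjugacies of Lemma 3.2. By Lemmas 3.2 and 4.3, the set $\mathcal L=\Lambda(\widehat H)\cap\Delta$ is compact modulo $\rho(K)$. We claim that it is empty.

Floyd's theorem [13] gives an equivariant continuous surjection from the circle $\partial H$ to $\Lambda(\rho_nH)$, which identifies only the two endpoints of each parabolic element. The preimage of $\Lambda(\rho_nK)$ is the limit set of $K$ in $\partial H$, and its complement has finitely many $K$-orbits of components. Choose $h_1,\dots,h_r\in H$ with attracting fixed points in representatives of these components. No nontrivial power of any $h_i$ lies in $K$. Every component of $\Lambda(\rho_nH)-\Lambda(\rho_nK)$ contains a $K$-translate of some $z_{h_i}(\rho_n)$.

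Choose a $K$-invariant open set $O$ with $\mathcal L\subset O\subset\Delta$, whose closure in $\Delta$ is compact modulo $K$. Its frontier in $\overline{\mathbf C}$ lies in $\Lambda(\rho K)\cup\rho(K)Q$, where $Q$ is compact and misses $\Lambda(\widehat H)$. For large $n$, the set $\phi_n(Q)$ misses $\Lambda(\rho_nH)$. So each component of $\Lambda(\rho_nH)-\Lambda(\rho_nK)$ lies in $\phi_n(O)$ or misses it.

If $\mathcal L\neq\emptyset$, then by Lemma 4.1 some component lies in $\phi_n(O)$ for all large $n$. Hence $z_{h_i}(\rho_n)\in\phi_n(O)$ for some $i$ and infinitely many $n$. In the limit,
$$z_{h_i}(\rho)\in\overline O\cap\Lambda(\rho A)\subset\Lambda(\rho K).$$
By (D4), a nontrivial power of $h_i$ lies in $K$. This contradiction proves the claim.

Thus $\Delta\subset\Omega(\widehat H)$. For $u\in J$ and large $n$, the points $z_b(\rho_n)$ and $\rho_n(u)z_b(\rho_n)$ lie in one component of $\Omega(\rho_nH)$. The plane $F'$ accumulates only on $\Lambda(\rho_nH)$, so both points have side $F'$. Hence $uF'=F'$, and $J=K$ is stiff.

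But a puncture of $\Delta/\rho(J)$ would give a rank one cusp, contrary to Lemma 3.2. If there is no puncture, then $J$ has finite index in $H_F$, contrary to Lemma 3.1. This proves condition 2.

*Sufficiency.* We apply Proposition 8.1 with $m=1$. Fix a nonabelian $A$, and let $s$ be a primitive shuffle from $R=R^y_A$ to $R'=R^x_A$. We may take its solid tori $\mathcal V_0$ and $\mathcal V_0'$ to be all the primitive solid torus components [3, Proposition 6.1].

Consider each bundle component $X$ of $\Sigma(R)$ for which $X\cap\partial R$ contains a pinchable curve not homotopic into $\mathcal V_0$, and choose one such curve. If $X$ is a product, add to $\mathcal V_0$ a neighborhood of the vertical annulus over the curve. If $X$ is twisted, add a regular neighborhood of the curve. The result $\mathcal V$ is a primitive system, by (Σ2) and the following observation.

A solid torus component stabilized by a nontrivial power of a pinchable element $a$ is primitive. Indeed, by (Σ2) it has stabilizer $\langle a\rangle$ and meets the plane on which $a$ is simple.

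Let $e$ issue from $v_A$, and put $F=d^y(e)$ and $F'=d^x(e)$. Let $g\neq1$ be a power of a pinchable element $a$ which stabilizes both planes. It suffices to verify either (a), or (b) with $a_eF'=F'$.

The map $\widetilde s$ identifies the trees dual to the frontiers of $\widetilde{\mathcal V}_0$ and $\widetilde{\mathcal V}_0'$. The vertex spaces met by $F$, and those met by $F'$, form $g$-invariant subtrees. If $g$ has an axis, both subtrees contain it, so $F$ and $F'$ meet corresponding solid tori. The same holds, by (Σ2), if $g$ fixes a solid torus vertex. In both cases (b) holds and $a_eF'=F'$.

Otherwise $g$ fixes just one vertex, a complementary component $\widetilde Y$, and it belongs to both subtrees. The set $F'\cap\widetilde s(\widetilde Y)$ is connected, so it comes from a $g$-invariant plane $F''$ of $R$. If $F''=F$, then (a) holds.

If $F''\neq F$, then (Σ1) gives a $g$-invariant component $\widetilde X$ meeting $F$, $F''$ and the plane on which $a$ is pinchable. It is not a thickened torus, and by the observation it is not a solid torus. So it is a bundle in $\widetilde Y$, whose two planes are $F$ and $F''$. The curve $a$ is isotopic into $X\cap\partial R$, so we added a solid torus $V$ inside $X$.

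Some lift $\widetilde V\subset\widetilde X$ meets $F$; in the twisted case this is because $X\cap\partial R$ is connected. The plane $F''$ meets a component of $\widetilde X-\widetilde{\mathcal V}$ adjacent to $\widetilde V$, so (b) holds. The stabilizer of $\widetilde V$ preserves $\widetilde X$ and $F$, hence $F''$, and hence $F'$. □

*Proof of Theorem* B. By (D1), every component of $AH(M)$ is a union of fibers of $\Psi$, and every fiber is nonempty. By Corollary 8.2, types with the same image in $\widehat{\mathcal A}(M)$ occur in the same component.

Conversely, suppose that $x$ and $y$ occur in the same component. By (D2), their pieces are primitive shuffle equivalent. Shuffle the pieces of $x$ to obtain a type $x'$ with the same pieces as $y$. It occurs in the same component, so Theorem 7.1 and Lemma 5.1 show that $x'$ and $y$ are related by leaps. This proves the first assertion.

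The second assertion is the combination of Theorem 7.1, Lemma 5.1 and Corollary 8.2. □

## 10. Proofs of corollaries

In this section all trees are taken without vertices of valence one, so every label is of the form $\sigma_A(B)$.

*Proof of Corollary* 1. A nonabelian piece has either one chamber or infinitely many. For suppose there are finitely many, and let $F$ and $F'$ be free planes. Choose $a$ pinchable on $F$. Some nontrivial power of $a$ preserves the chamber of $F'$, so $F\sim F'$ by $(*)$.

Every choice of pieces occurs in some model. If a piece has infinitely many chambers, varying one label produces infinitely many components, by Theorem B. If every piece has one chamber, Theorem B shows that the components correspond to the choices of a primitive shuffle class for each conjugacy class of factors. There are $2^t\prod_i|\widehat{\mathcal A}(R_i)|$ such choices, and this number is finite exactly when no $R_i$ has double trouble.

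For a closed hyperbolic surface group the only piece is an $I$-bundle. A pinchable element stabilizes both of its planes, so it has one chamber. This gives the last assertion. □

*Proof of Corollary* 2. Suppose every piece of $y$ has one chamber. By Theorem B, its component consists of all representations whose pieces are primitive shuffle equivalent to those of $y$. This set is open by (D2).

Suppose instead that $R^y_A$ has more than one chamber. Let $F$ be the label of an edge at $v_A$, let $a$ be pinchable on $F$, and let $F'\not\sim F$. Then $a^jF'\not\sim F$ for all $j$. Corollary 8.2 gives a sequence of representations of types $y(a^{j_n}F')$ converging to a representation of type $y$. By Theorem B, no term lies in the component of the limit. That component is therefore not open, and $AH(M)$ is not locally connected. Since components are closed, the sequence visits infinitely many of them.

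If $R_i$ contains no essential annulus, neither does any manifold in $\mathcal A(R_i)$ [16]. Equality of planes then obeys $(*)$, so each of the infinitely many free planes is a chamber. Hence no component is open. □

*Proof of Corollary* 3. Let $\alpha$ and $\beta$ be simple closed curves which together fill a closed orientable surface $S$ of genus at least two. Form an oriented manifold $R$ from $S\times[0,1]$ by gluing an annular neighborhood of $\alpha\times\{1\}$ to one of $\beta\times\{0\}$. Then $R$ is irreducible and atoroidal, with incompressible boundary. Because the curves fill, $\Sigma(R)$ is a regular neighborhood of the gluing annulus. This solid torus has only two frontier annuli, so $R$ is alone in its primitive shuffle class. Let $M$ be the boundary connected sum of $R$ and a solid torus, and put $A=\pi_1(R)$.

The procedure of Proposition 6.1 first removes the gluing annulus. It then removes $S\times[0,1]$, which is an $I$-bundle carrying the pinchable element $\alpha$. So $R$ has one chamber, and all types with piece $R$ occur in one component of $AH(M)$.

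The infinite cyclic cover dual to the gluing annulus assigns an integer height to each of its lifts. When $\partial R$ is cut along the boundary of the annulus, each part abuts the annulus from one side only. Hence all lifts meeting a given plane have the same height, which we call the height of the plane. Every integer occurs. By (Σ1), two planes stabilized by a common nontrivial element have the same height.

Fix a factor $B\neq A$. If $x$ has piece $R$, Theorem A shows that the piece and the height of $\sigma_A(B)$ are constant on $\overline{U_x}$. They are therefore constant along any finite chain of bumping components. Choosing one type of each height completes the proof. □
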